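# Which Lévy noises regularise a differential equation?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an arbitrary Lévy process in $\mathbb R^d$ with characteristic exponent $\Psi$. We show that $dU=b(t,U)\,dt+dX$ is weakly well posed for every bounded continuous $b$ if and only if $\liminf \operatorname{Re}\Psi(\xi)/|\xi|>0$, and for every bounded Borel $b$ if and only if $\operatorname{Re}\Psi(\xi)/|\xi|\to\infty$. We also find the exact criteria for time-independent drifts, assuming $d\ge2$ in the Borel case. In particular, uniqueness in law can fail for Cauchy noise with a bounded drift. Finally, we construct the refracted Lévy process of Kyprianou and Loeffen for every real Lévy process of unbounded variation, and express its resolvent through Wiener–Hopf factors.

## 1. Introduction

Let $X$ be a Lévy process in $\mathbb R^d$ with $X_0=0$ and $\mathbb Ee^{i\xi\cdot X_t}=e^{-t\Psi(\xi)}$. Consider

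$$U_t=x+X_t+\int_0^t b(s,U_s)\,ds. \tag{1}$$

A *weak solution* is an adapted process satisfying (1) on a filtered space on which $X$ is a Lévy process for the filtration. It is *strong* if it is adapted to the completed filtration of $X$. We say that $X$ **regularises** a class of drifts if, for every $b$ in the class and every $x$, a weak solution exists and its law is unique.

Kyprianou and Loeffen [KL] solved (1) for spectrally negative $X$ and $b=-\delta\mathbf 1_{(a,\infty)}$ with $\delta>0$, and called the solution a *refracted Lévy process*. They pointed out how little was known about bounded measurable drifts when $X$ has no Gaussian part. This raises two questions. Which Lévy processes regularise bounded drifts? Which can be refracted?

### Previous results

Brownian motion regularises bounded Borel drifts (Zvonkin [Zv], Veretennikov [V]). So do isotropic $\alpha$-stable processes with $\alpha>1$ (Komatsu [Ko]; see Chen–Wang [CW] for unbounded drifts).

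For general Lévy processes in $d=1$, Tanaka, Tsuchiya and Watanabe [TTW] treated bounded Borel $b(x)$ under the condition $\operatorname{Re}\Psi(\xi)/|\xi|\to\infty$. They also gave counterexamples to uniqueness for symmetric stable noise with $\alpha<1$. Under the same condition, Kurenok [Ku] proved weak existence for $b(t,x)$.

For Cauchy noise, uniqueness is known for small drifts (Tsuchiya [T]) and for continuous drifts. Chaudru de Raynal, Menozzi and Priola [CMP] cover continuous drifts for all nondegenerate symmetric $1$-stable processes. Zhao [Zh] asked, for $\alpha<1$, whether uniqueness can fail for large drifts in the scale-critical class. For $\alpha=1$ that class is $L^\infty$. I know of no earlier necessary and sufficient condition.

For $X$ of unbounded variation, the refraction equation was known to be well posed when $X$ has a Gaussian part, or when its Lévy measure is finite on one half-line. In general, well-posedness is taken as an assumption in the control literature [N, NPY]. Wu and Zhou [WZ, ZW] computed the law for jump diffusions whose jumps have rational transforms. They conjectured that their occupation identity holds in general [WZ, Conjecture 1].

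### New results

All limits below are as $|\xi|\to\infty$.

**Theorem 1.** *Let $X$ be any Lévy process in $\mathbb R^d$.*

**(a)** *$X$ regularises bounded continuous drifts $b(t,x)$ if and only if*
$$\liminf \operatorname{Re}\Psi(\xi)/|\xi|>0 .$$

**(b)** *$X$ regularises bounded Borel drifts $b(t,x)$ if and only if*
$$\operatorname{Re}\Psi(\xi)/|\xi|\to\infty .$$

**(c)** *$X$ regularises bounded continuous drifts $b(x)$ if and only if*
$$\liminf |\Psi(\xi)-ic\cdot\xi|/|\xi|>0\quad\text{for every }c\in\mathbb R^d .$$

**(d)** *$X$ regularises bounded Borel drifts $b(x)$ if, and for $d\geq2$ only if,*
$$|\Psi(\xi)|/|\xi|\to\infty .$$

*In each "only if" statement, failure of the condition gives a drift with two strong solutions from $x=0$ that have different laws. In each "if" statement with $d=1$, the solution is strong and pathwise unique.*

No symmetry, scaling, moment or smoothness assumption is made on the Lévy measure.

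**Corollary 2.**

*(i) For the Cauchy process, $\Psi(\xi)=|\xi|$, uniqueness in law fails for some bounded Borel $b(t,x)$. If $d\ge2$, it fails for some bounded Borel $b(x)$.*

*(ii) Let $X$ be real with no positive jumps. If $X$ has unbounded variation, then (1) has a unique strong solution for every bounded Borel $b(x)$. Otherwise uniqueness in law fails for some bounded continuous $b(x)$.*

For monotone drifts, unbounded variation is always enough.

**Theorem 3.** *Let $X$ be any real Lévy process of unbounded variation.*

*(i) Let $b:\mathbb R\to\mathbb R$ be bounded and monotone, and let $x\in\mathbb R$. Almost surely, (1) has exactly one solution among all càdlàg functions. This solution is strong.*

*(ii) Let $b=-\delta\mathbf 1_{(0,\infty)}$ with $\delta\in\mathbb R$, and put $Y_t=X_t-\delta t$. Let $\zeta$ be an independent exponential time. Let $\overline X,\underline X,\overline Y,\underline Y$ be independent variables with the laws of the suprema and infima of $X$ and $Y$ over $[0,\zeta]$. Put $W=x+\overline X+\underline Y$. Then*

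$$\mathbb E[e^{i\xi U_\zeta};U_\zeta>0]=\frac{\mathbb Ee^{i\xi\overline Y}}{\mathbb Ee^{i\xi\overline X}}\;\mathbb E[e^{i\xi W};W>0],$$

$$\mathbb E[e^{i\xi U_\zeta};U_\zeta\le0]=\frac{\mathbb Ee^{i\xi\underline X}}{\mathbb Ee^{i\xi\underline Y}}\;\mathbb E[e^{i\xi W};W\le0].$$

At $\xi=0$ this gives $\mathbb P(U_\zeta>0)=\mathbb P(W>0)$. This is the Wu–Zhou identity, now for every process of unbounded variation.

These criteria are distinct. The pure jump process with Lévy measure $y^{-2}(\log(1/|y|))^{-1}dy$ on $(-\frac12,0)$ has unbounded variation and $\operatorname{Re}\Psi(\xi)=o(|\xi|)$. It regularises all bounded Borel $b(x)$, but not all bounded continuous $b(t,x)$. Its symmetrisation regularises all bounded monotone $b(x)$, but not all bounded continuous $b(x)$.

Two questions are not settled here: the exact criterion in (d) when $d=1$, and pathwise uniqueness when $d\ge2$.

### Methods

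Sufficiency rests on an $L^p$ gradient estimate for arbitrary Lévy resolvents. Its proof adapts the obstacle decomposition that Ouyang, Spector and Stockdale [OSS] used for the Riesz transform. Perturbation and localisation then follow Stroock and Varadhan. The counterexamples use iterated homogenisation, in the spirit of convex integration and of Nadirashvili's example [Na] for measurable diffusion coefficients.

## 2. A gradient estimate

Let $Z$ be a Lévy process in $\mathbb R^m$ with exponent $\Phi$. Its resolvent
$$R_\lambda f(z)=\mathbb E\int_0^\infty e^{-\lambda t}f(z+Z_t)\,dt$$
has Fourier multiplier $1/(\lambda+\Phi)$. The operator $\lambda R_\lambda$ is convolution with a probability measure.

**Lemma 4.** *Suppose $A:=\sup_\xi|\xi_j|/|\lambda+\Phi(\xi)|<\infty$. Then for $1<p<\infty$,*
$$\|\partial_jR_\lambda f\|_p\le C_pA\|f\|_p,$$
*where $C_p$ depends only on $p$.*

*Proof.* Plancherel's theorem gives the case $p=2$. We prove a weak $(1,1)$ bound.

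Let $\mathcal K$ be the cone of nonnegative functions in $L^1\cap L^2$. Fix $f\in\mathcal K$ and $a>0$. For $N\ge n\ge1$ put
$$T_{n,N}u=R_{\lambda+N}\big(f+Nu-\min(nu,a)\big).$$
The function $s\mapsto Ns-\min(ns,a)$ is nondecreasing, $N$-Lipschitz and zero at $0$. So $T_{n,N}$ is an order-preserving contraction of $\mathcal K$, with constant $N/(N+\lambda)$.

Taking Fourier transforms shows that the fixed point equation is equivalent to
$$u_n=R_\lambda(f-g_n),\qquad g_n=\min(nu_n,a).$$
Thus the fixed point $u_n$ does not depend on $N$. Since $T_{n+1,N}\le T_{n,N}$, the $u_n$ decrease to some $u\geq0$, and they converge in $L^2$.

Integrating the equation gives $\|g_n\|_1\le\|f\|_1$, and hence $\|g_n\|_2^2\le a\|f\|_1$. On $\{u>0\}$ we have $g_n\to a$. Let $g$ be a weak $L^2$ limit point of $(g_n)$. Using Fatou's lemma for the last bound, we obtain
$$R_\lambda f=u+R_\lambda g,\qquad \|g\|_2^2\le a\|f\|_1,\qquad |\{u>0\}|\le\|f\|_1/a .$$

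Since $\partial_ju\in L^2$, the function $u$ is absolutely continuous on almost every line in the $j$th direction. Hence $\partial_ju=0$ almost everywhere on $\{u=0\}$. Chebyshev's inequality now gives
$$|\{|\partial_jR_\lambda f|>s\}|\le \frac{\|f\|_1}{a}+\frac{A^2a\|f\|_1}{s^2}.$$
For $a=s/A$ the right side is $2A\|f\|_1/s$.

Splitting a general $f$ into positive and negative parts and applying Marcinkiewicz interpolation proves the case $1<p<2$. The case $p>2$ follows by duality, because $-Z$ has the same constant $A$. ∎

## 3. Sufficiency in Theorem 1

We treat the four cases together. Fix $c\in\mathbb R^d$.

- In (c) and (d), put $m=d$, $Z_t=X_t+ct$ and $\kappa(c)=\liminf|\Psi(\xi)-ic\cdot\xi|/|\xi|$.
- In (a) and (b), include time in the state. Put $m=d+1$, $Z_t=(t,X_t+ct)$ and $\kappa(c)=\liminf\operatorname{Re}\Psi(\xi)/|\xi|$. Set $b(t,\cdot)=b(0,\cdot)$ for $t<0$.

Let $\nabla$ be the gradient in the $d$ space variables and let $\mathcal L$ be the generator of $Z$. By Itô's formula, every weak solution of (1) gives a càdlàg solution of the martingale problem for
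$$\mathcal A=\mathcal L+(b-c)\cdot\nabla .$$
The test functions are the smooth functions on $\mathbb R^m$ that vanish at infinity together with all their derivatives. The operator $\mathcal A$ does not depend on $c$.

**Proposition 5.** *There is $\gamma_d>0$ with the following property. Let $b$ be Borel with $K:=\sup|b-c|<\gamma_d\kappa(c)$. Then, for every initial law, a weak solution exists and the martingale problem for $\mathcal A$ has a unique solution.*

*Proof.* Put $p=d+2$, $p'=p/(p-1)$ and $\gamma_d=1/(2dC_p)$. Choose $k$ with $K/\gamma_d<k<\kappa(c)$.

*Resolvent bounds.* Since $\operatorname{Re}\Phi\ge0$, we have $|\lambda+\Phi|\ge\max(\lambda,|\Phi|)$. So for all large $\lambda$ we have $|\lambda+\Phi|\ge k|\xi|$ everywhere, where $\xi$ is the space frequency. Lemma 4 gives
$$K\|\nabla R_\lambda f\|_p\le\tfrac12\|f\|_p. \tag{2}$$
For large $\lambda$ we also have
$$\|R_\lambda f\|_\infty\le C_\lambda\|f\|_p. \tag{3}$$

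When $m=d$, (3) follows from Lemma 4 and Morrey's inequality. When $m=d+1$, we have $\operatorname{Re}\Psi(\xi)\ge k|\xi|-C$. So $X_t+ct$ has a density $\pi_t\le C'e^{Ct}t^{-d}$, and
$$\int_0^\infty\!\!\int(e^{-\lambda t}\pi_t)^{p'}dx\,dt\le\int_0^\infty e^{-\lambda p't}\|\pi_t\|_\infty^{1/(d+1)}dt<\infty .$$
Hölder's inequality then gives (3).

*An a priori estimate.* Let $U$ be any solution of the martingale problem, and put $\mu(f)=\mathbb E\int_0^\infty e^{-\lambda t}f(U_t)\,dt$. For $f\in C_c^\infty$, testing with $R_\lambda f$ gives
$$\mu\big(f-(b-c)\cdot\nabla R_\lambda f\big)=\mathbb E R_\lambda f(U_0). \tag{4}$$

Let $\rho_\varepsilon$ be a standard even mollifier, and put $N_\varepsilon=\|\mu*\rho_\varepsilon\|_{p'}<\infty$. Apply (4) to $f*\rho_\varepsilon$. Since $\mu$ is positive, (2) and (3) give
$$|\mu(f*\rho_\varepsilon)|\le C_\lambda\|f\|_p+K\mu\big(|\nabla R_\lambda f|*\rho_\varepsilon\big)\le(C_\lambda+\tfrac12N_\varepsilon)\|f\|_p .$$
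So $N_\varepsilon\le2C_\lambda$. Letting $\varepsilon\to0$ shows that $\mu$ has a density in $L^{p'}$, and
$$\mu(|f|)\le2C_\lambda\|f\|_p\quad\text{for all Borel }f. \tag{5}$$

*Uniqueness.* By (2), (3) and (5), identity (4) extends to all $f\in L^p$. By (2), the operator $I-(b-c)\cdot\nabla R_\lambda$ is invertible on $L^p$. So the initial law determines $\mu$ for all large $\lambda$. By right-continuity, it determines the law of each $U_t$. Uniqueness of one-dimensional marginals for every initial law implies uniqueness of the solution [EK, Theorem 4.4.2].

*Existence.* The drifts $b_n=b*\rho_{1/n}$ are Lipschitz, satisfy $|b_n-c|\le K$, and converge to $b$ in $L^p_{\rm loc}$. Let $U^n=U_0+Z+D^n$ be the corresponding solutions.

The paths $D^n$ are $K$-Lipschitz. So along a subsequence $(U_0,Z,D^n)$ converges in law to some $(U_0,Z,D)$, and $Z$ is a Lévy process for the filtration of this triple. Put $U=U_0+Z+D$.

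Estimate (5) holds for each $U^n$ with the same constant, and therefore for $U$. Together with tightness of $\sup_{t\le T}|U^n_t|$, it gives
$$\lim_{j\to\infty}\limsup_{n\to\infty}\mathbb E\int_0^T|b_n-b_j|(U^n_t)\,dt=0,\qquad\lim_{j\to\infty}\mathbb E\int_0^T|b-b_j|(U_t)\,dt=0 .$$
For fixed $j$, the integral of the continuous function $b_j$ along $U^n$ passes to the limit. Letting $j\to\infty$ then gives $D_t=\int_0^t(b-c)(U_s)\,ds$. ∎

Under the conditions in (b) and (d) we have $\kappa(0)=\infty$. Proposition 5 then applies to every bounded Borel $b$.

Under the conditions in (a) and (c) we have $\kappa(c)>0$ for all $c$. Let $b$ be bounded and continuous. Existence follows from the same tightness argument, without (5), since $b_n\to b$ locally uniformly.

For uniqueness, fix $z_0\in\mathbb R^m$ and put $c=b(z_0)$. The drift equal to $b$ on a small ball around $z_0$, and to $c$ elsewhere, satisfies Proposition 5. So $\mathcal A$ agrees near each point with an operator whose martingale problem is well posed. By the localisation theorem [EK, Theorems 4.6.1 and 4.6.2], this implies uniqueness for $\mathcal A$.

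Finally let $d=1$. We use an argument that goes back to [TTW]. Let $U$ and $\tilde U$ be solutions on one filtered space, with the same $X$ and $x$. Then $Q=\tilde U-U$ is Lipschitz, and $(Q_+)'=\mathbf 1_{\{Q>0\}}Q'$ almost everywhere. So $\max(U,\tilde U)=U+Q_+$ is also a solution. It dominates $U$ and $\tilde U$ and has the same law as both, so all three coincide. Weak existence and pathwise uniqueness give a strong solution by the Yamada–Watanabe theorem [Kz].

## 4. Averaging

In Sections 4–6, $Z$ is a Lévy process in $\mathbb R^m$ with exponent $\Phi$, and $\mathbf e$ is a unit vector. For a scalar function $v$ we study
$$U_t=Z_t+\mathbf eD_t,\qquad D_t=\int_0^tv(U_s)\,ds. \tag{6}$$

Call $v$ *tame* if it is bounded and Borel, and for some $L$ we have $|v(z+s\mathbf e)-v(z)|\le L|s|$ for all $z,s$. Picard iteration then gives a unique solution $(U^v,D^v)$, and it is strong.

**Lemma 6.** *Let $v$ be tame with constant $L$. Let $D$ be continuous with $D_0=0$, and suppose*
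$$D_t-D_s\ge\int_s^tv(Z_u+\mathbf eD_u)\,du-\varepsilon\qquad(0\le s<t\le T).$$
*Then $D\ge D^v-\varepsilon e^{LT}$ on $[0,T]$. The same holds with both inequalities reversed and $-\varepsilon$ replaced by $+\varepsilon$.*

*Proof.* Put $Q=D^v-D$. Suppose $Q_t>0$, and let $s$ be the last zero of $Q$ before $t$. Then $Q_u\le\varepsilon+L\int_s^uQ$ for $u\in[s,t]$. Apply Gronwall's lemma. The other case is symmetric. ∎

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $B:\mathbb R^m\times\mathbb T\to(0,\infty)$ be Lipschitz, bounded, and bounded away from zero. Its harmonic mean is the Lipschitz function
$$\bar B(z)=\Big(\frac1{2\pi}\int_{\mathbb T}\frac{d\theta}{B(z,\theta)}\Big)^{-1}.$$

**Lemma 7.** *Let $0<\eta\le1$ and $T>0$. Suppose that $r_n:=\xi_n\cdot\mathbf e\to\infty$ and that $|\Phi(\xi_n)|\le\eta r_n$ for large $n$. Then there are a constant $C_B$, depending only on $B$, and random variables $\varepsilon_n\ge0$ with $\mathbb E\varepsilon_n\to0$, such that the following holds for large $n$.*

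*If $U=Z+\mathbf eD$ with $D$ Lipschitz, and $D'_u=B(U_u,\xi_n\cdot U_u)$ almost everywhere on an interval $[s,t]\subset[0,T]$, then*
$$\Big|D_t-D_s-\int_s^t\bar B(U_u)\,du\Big|\le C_B\,\eta^{1/3}(t-s)+\varepsilon_n. \tag{7}$$

The statement is pathwise, so the interval may be random.

*Proof.* The process $e^{i\xi\cdot Z_u}-1+\Phi(\xi)\int_0^ue^{i\xi\cdot Z_w}dw$ is a martingale. Also $\mathbb E|e^{i\xi\cdot Z_h}-1|^2\le2h|\Phi(\xi)|$. By Doob's inequality, if $h|\Phi(\xi)|\le1$ then
$$\mathbb E\sup_{u\le h}|e^{i\xi\cdot Z_u}-1|\le6\sqrt{h|\Phi(\xi)|}.$$

Put $h=\eta^{-1/3}/r_n$ and
$$\Delta_j=h+\sup_{u\le h}\Big(1\wedge|Z_{jh+u}-Z_{jh}|+\big|e^{i\xi_n\cdot(Z_{jh+u}-Z_{jh})}-1\big|\Big).$$
These variables are i.i.d. and bounded. Since $h\to0$ and $h|\Phi(\xi_n)|\le\eta^{2/3}$, we have $\mathbb E\Delta_j\le7\eta^{1/3}$ for large $n$.

Consider a block $[jh,jh+h]\subset[s,t]$. Put $y=U_{jh}$ and $\theta_u=\xi_n\cdot y+r_n(D_u-D_{jh})$. Then $\xi_n\cdot U_u=\theta_u+\xi_n\cdot(Z_u-Z_{jh})$. So on the block
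$$D'_u=B(y,\theta_u)+O(\Delta_j),$$
where implied constants depend only on $B$. Divide by $B(y,\theta_u)$ and integrate:
$$\frac1{r_n}\int_{\theta_{jh}}^{\theta_{jh+h}}\frac{d\theta}{B(y,\theta)}=h+O(h\Delta_j).$$

By periodicity, the left side is $(D_{jh+h}-D_{jh})/\bar B(y)+O(1/r_n)$. Moreover $1/r_n=h\eta^{1/3}$, and $\bar B(U_u)=\bar B(y)+O(\Delta_j)$ on the block. Hence
$$D_{jh+h}-D_{jh}=\int_{jh}^{jh+h}\bar B(U_u)\,du+O(h\Delta_j+h\eta^{1/3}).$$

Sum over the blocks. The at most two incomplete blocks contribute $O(h)$. This gives (7) with
$$\varepsilon_n=C\Big(h+\max_{k\le T/h}\Big|\sum_{j<k}h(\Delta_j-\mathbb E\Delta_j)\Big|\Big).$$
By Doob's inequality, $\mathbb E\varepsilon_n=O(h+\sqrt{Th})\to0$. ∎

## 5. Non-uniqueness for a continuous drift

**Proposition 8.** *Suppose $r_n=\xi_n\cdot\mathbf e\to\infty$ and $\Phi(\xi_n)/r_n\to0$. Then, for some bounded continuous $v$, equation (6) has two strong solutions with different laws.*

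*Proof.* Lemma 7 applies for every $\eta\in(0,1]$. Combined with Lemma 6, it shows that the drifts $w_n(z)=B(z,\xi_n\cdot z)$ satisfy
$$\mathbb E\sup_{t\le T}|D^{w_n}_t-D^{\bar B}_t|\to0. \tag{8}$$
We use this to bring two drifts together while hardly moving their solutions.

Put $M_k=(5/4)^k$. We construct bounded Lipschitz functions $s_k,g_k$ on $\mathbb R^m$ such that
$$s_k\ge\tfrac12,\qquad g_k\ge0,\qquad s_k\ge M_k\ \text{ wherever }g_k>0. \tag{9}$$
The two drifts are
$$v_k^+=\frac1{s_k},\qquad v_k^-=\frac1{s_k+g_k},$$
and we write $D^\pm_k=D^{v_k^\pm}$. By (9), $0\le v_k^+-v_k^-\le1/M_k$. Start with $s_0=g_0=1$.

Fix a Lipschitz function $\chi\ge0$ on $\mathbb T$ with mean $1$ and support in $\{\cos\theta\ge\frac12\}$. Given $s_k$ and $g_k$, set
$$S(z,\theta)=s_k(z)+\big(s_k(z)-\tfrac12M_k\big)_+\cos\theta,\qquad G(z,\theta)=g_k(z)\chi(\theta).$$
These functions have three properties.

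1. At each point, either $S=s_k$ or both are at least $M_k/2$. Hence $S\ge\frac12$ and $|1/S-1/s_k|\le2/M_k$.
2. Where $G>0$, we have $S\ge M_k+M_k/4=M_{k+1}$.
3. The harmonic means of $1/S$ and $1/(S+G)$ are $v_k^+$ and $v_k^-$.

Put $s_{k+1}(z)=S(z,\xi_n\cdot z)$ and $g_{k+1}(z)=G(z,\xi_n\cdot z)$. Properties 1 and 2 give (9) for $k+1$. By property 3 and (8), we can choose $n$ so large that, for both signs,
$$\mathbb E\sup_{t\le k+1}|D_{k+1}^\pm(t)-D_k^\pm(t)|\le2^{-k-4}. \tag{10}$$

Since $\sum1/M_k<\infty$, the sequences $v_k^+$ and $v_k^-$ converge uniformly to the same bounded continuous function $v$. By (10), the $D_k^\pm$ converge almost surely, locally uniformly, to adapted processes $D^\pm$. Both limits solve (6) with drift $v$.

We started from $D_0^+(1)=1$ and $D_0^-(1)=\frac12$. So (10) gives $\mathbb ED^+(1)\ge\frac78$ and $\mathbb ED^-(1)\le\frac58$. Since $D^\pm(1)=\int_0^1v(U^\pm_s)\,ds$ is the same functional of the two paths, their laws differ. ∎

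## 6. Non-uniqueness for a Borel drift

When $\Phi(\xi_n)/r_n$ is merely bounded, Lemma 7 leaves an error of fixed size, so the gap between the two drifts cannot be sent to zero. We keep the gap fixed and shrink the set on which the drifts differ. A second coordinate serves as a clock.

**Proposition 9.** *Suppose $r_n=\xi_n\cdot\mathbf e\to\infty$ and $\Phi(\xi_n)=O(r_n)$. Suppose there is $\mathbf n\perp\mathbf e$ such that $\Gamma_t=\mathbf n\cdot Z_t$ is neither zero nor compound Poisson. Then, for some bounded Borel $v$, equation (6) has two strong solutions with different laws.*

*Proof.* **Preparation.** First,
$$\int_0^\infty\mathbb P(\Gamma_t=y)\,dt=0\quad\text{for every }y. \tag{11}$$
Indeed, $\Gamma_t$ has no atoms for $t>0$ unless $\Gamma$ is a compound Poisson process plus a drift [S, Theorem 27.4]. In that case the drift is nonzero, so $\mathbb P(\Gamma_t=y)>0$ for only countably many $t$.

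Put $B(\theta)=26-24\cos\theta$. The harmonic mean of $\alpha-\beta\cos\theta$ is $\sqrt{\alpha^2-\beta^2}$. So the harmonic means of $B+1$ and $B-1$ are
$$\sqrt{153}>12+\tfrac13\qquad\text{and}\qquad7<8-\tfrac13 . \tag{12}$$
Thus a gap of $2$ between the drifts produces a gap of more than $4$ between the mean velocities.

Fix $\eta\in(0,1]$ so that $C_{B\pm1}\,\eta^{1/3}\le\frac13$ in Lemma 7. We may assume $|\Phi(\xi_n)|\le\eta r_n$. Indeed, $Z_{t/a}$ has exponent $\Phi/a$, and a solution for this noise with drift $v$ becomes, after a linear time change, a solution for $Z$ with drift $av$.

Call $A\subset\mathbb R$ *dyadic* if, for a single $N$, it is a union of cells $[j2^{-N},(j+1)2^{-N})$. Put
$$\nu(A)=\int_0^\infty e^{-t}\,\mathbb P(\Gamma_t\in A)\,dt .$$

**The induction.** We construct dyadic sets $A_0\supset A_1\supset\cdots$ and tame drifts $v_k^\pm$ with $|v_k^\pm|\le90$. Writing $D_k^\pm=D^{v_k^\pm}$, they will satisfy:

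1. If $\mathbf n\cdot z\in A_k$, then $v_k^\pm(z)=10\pm2$.
2. If $\mathbf n\cdot z\notin A_k$, then $v_k^+(z)=v_k^-(z)=v_{k+1}^\pm(z)$.
3. $\nu(A_{k+1})\le\frac23\nu(A_k)$.
4. $\mathbb E\sup_{t\le k+1}\big(\pm(D_k^\pm(t)-D_{k+1}^\pm(t))\big)_+\le2^{-k-1}$.

Start with $A_0=\mathbb R$ and $v_0^\pm=10\pm2$. Suppose stage $k$ is given, and put $T=k+1$.

**Step 1: halve the gap.** Define tame drifts
$$w^\pm(z)=\begin{cases}B(\xi_n\cdot z)\pm1,&\mathbf n\cdot z\in A_k,\\ v_k^\pm(z),&\mathbf n\cdot z\notin A_k.\end{cases}$$
We claim that $n$ can be chosen so that, for both signs,
$$\mathbb E\sup_{t\le T}\big(\pm(D_k^\pm(t)-D^{w^\pm}_t)\big)_+\le2^{-k-2}. \tag{13}$$

Let $\varepsilon_n$ be the larger of the errors in Lemma 7 for $B+1$ and $B-1$. Pass to a subsequence along which $\varepsilon_n\to0$ almost surely.

Let $E=\{u\in[0,T]:\Gamma_u\in A_k\}$. By (11), almost surely, for almost every $u$ the path $\Gamma$ is continuous at $u$ and $\Gamma_u\notin\partial A_k$. So $E$ differs from its interior by a null set. Given $\beta>0$, the set $E$ therefore contains $J<\infty$ disjoint intervals that cover all but measure $\beta$ of it. These intervals do not depend on $n$.

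Since $\mathbf n\perp\mathbf e$, every solution has $\mathbf n\cdot U=\Gamma$. So Lemma 7 applies on the intersection of each of these intervals with any $[s,t]\subset[0,T]$. By (12), we get for all $s<t\le T$
$$\pm\int_s^t(w^\pm-v_k^\pm)(U_u^{w^\pm})\,du\ge-J\varepsilon_n-50\beta .$$

As $\beta$ is arbitrary, the supremum over $s<t$ of the negative part of the left side tends to $0$ almost surely. It is bounded, so it tends to $0$ in $L^1$. Now apply Lemma 6 with $v=v_k^\pm$, whose Lipschitz constant does not depend on $n$. This gives (13). Fix such an $n$.

**Step 2: restore the gap on half of the set.** Take $N$ so large that $A_k$ is a union of cells of length $2^{-N}$. Let $\sigma:\mathbb R\to\{-1,1\}$ be constant on each cell. Choose its values as independent fair signs, independent of $Z$. Put $q^\pm=v_k^\pm-w^\pm$ and
$$v_{k+1}^\pm(z)=w^\pm(z)+\sigma(\mathbf n\cdot z)\,q^\pm(z),\qquad A_{k+1}=A_k\cap\{\sigma=1\}.$$

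There are three regions.

- If $\mathbf n\cdot z\notin A_k$, nothing has changed.
- If $\mathbf n\cdot z\in A_{k+1}$, the new drifts equal $10\pm2$.
- If $\mathbf n\cdot z\in A_k\setminus A_{k+1}$, both equal $2B(\xi_n\cdot z)-10\in[-6,90]$.

So properties 1 and 2 persist. The new drifts are tame, with a constant $L$ independent of $N$ and $\sigma$, because $\sigma(\mathbf n\cdot z)$ is constant in the direction $\mathbf e$.

The process $D^{w^\pm}$ does not depend on $\sigma$. It solves the equation with drift $v_{k+1}^\pm$ up to the error
$$I_t^\pm=\int_0^t\sigma(\Gamma_u)\,q^\pm(U_u^{w^\pm})\,du .$$
Averaging over the signs and using (11), we find that as $N\to\infty$
$$\mathbb E(I_t^\pm)^2\le(\sup|q^\pm|)^2\int_0^t\!\!\int_0^t\mathbb P\big(|\Gamma_u-\Gamma_{u'}|<2^{-N}\big)\,du\,du'\to0 .$$
The paths $I^\pm$ are uniformly Lipschitz, so $\mathbb E\sup_{t\le T}|I^\pm_t|\to0$. By Lemma 6,
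$$\mathbb E\sup_{t\le T}|D_{k+1}^\pm(t)-D_t^{w^\pm}|\le2e^{LT}\,\mathbb E\sup_{t\le T}|I_t^\pm|\to0 .$$

Hence, with probability tending to $1$, the conditional expectation given $\sigma$ of the left-hand supremum is at most $2^{-k-2}$ for both signs. Also $\nu(A_{k+1})$ has mean $\frac12\nu(A_k)$, so property 3 holds with probability at least $\frac14$. For large $N$, fix one realisation of $\sigma$ for which both events occur. With (13), this gives property 4 and completes the induction.

**The limit.** Define $v(z)=v_k^\pm(z)$ if $\mathbf n\cdot z\notin A_k$ for some $k$, and $v(z)=0$ otherwise. By property 2 this is a well-defined bounded Borel function.

For each $t$, the sequence $\pm D_k^\pm(t)$ is bounded. By property 4, its downward increments are almost surely summable, so it converges. The paths are uniformly Lipschitz, so $D_k^\pm\to D^\pm$ locally uniformly. The limits are adapted.

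By property 3, $\nu(\bigcap_kA_k)=0$. So almost surely, for almost every $t$, we have $\Gamma_t\notin A_k$ for some $k$. For such $t$ and all $j\ge k$, we have $v_j^\pm=v$ on the whole line $Z_t+\mathbb R\mathbf e$, and $v$ is continuous on that line. By dominated convergence, both $D^+$ and $D^-$ solve (6) with drift $v$.

Property 4 gives $\mathbb ED^+(1)\ge11$ and $\mathbb ED^-(1)\le9$. As before, the laws differ. ∎

### Necessity in Theorem 1

Suppose one of the four conditions fails along a sequence $|\xi_n|\to\infty$. We may assume $\xi_n/|\xi_n|\to\mathbf e_0$, so that $\xi_n\cdot\mathbf e_0\sim|\xi_n|$.

For (a) and (b), take $Z_t=(t,X_t)$ and $\mathbf e=(0,\mathbf e_0)$. Then $\Phi(\tau,\xi)=\Psi(\xi)-i\tau$. At the frequencies $(\operatorname{Im}\Psi(\xi_n),\xi_n)$ this equals $\operatorname{Re}\Psi(\xi_n)$. Proposition 8 gives (a). Proposition 9, with $\Gamma_t=t$, gives (b).

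For (c), apply Proposition 8 to $Z_t=X_t+ct$, and take $b=c+v\mathbf e_0$.

For (d) with $d\ge2$, choose a unit vector $\mathbf n\perp\mathbf e_0$. If $\mathbf n\cdot X$ is zero or compound Poisson, then $\Psi$ is bounded on $\mathbb R\mathbf n$, and the condition in (c) already fails. Otherwise apply Proposition 9 to $Z=X$. Theorem 1 is proved. ∎

### Proof of Corollary 2

Part (i) is immediate. For (ii), suppose first that $X$ has unbounded variation. If $X$ has a Gaussian part, the condition in (d) is clear. Otherwise the Lévy measure $\Pi$ of $-X$ satisfies $\int_0^1y\,\Pi(dy)=\infty$. Fatou's lemma then gives
$$\frac{|\operatorname{Im}\Psi(\xi)|}{|\xi|}\ge\int_0^1\Big(y-\frac{\sin\xi y}{\xi}\Big)\Pi(dy)-O(1)\to\infty ,$$
so (d) applies.

If $X$ has bounded variation and linear drift $\gamma$, then $\Psi(\xi)/\xi\to-i\gamma$. So the condition in (c) fails at $c=-\gamma$. ∎

## 7. Refracted Lévy processes

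In this section $X$ is real and has unbounded variation. We use Rogozin's theorem: almost surely $\limsup_{t\downarrow0}X_t/t=+\infty$ [S, Theorem 47.1].

**Lemma 10.** *Almost surely, for every Lipschitz function $g$, the set $\{t:X_t=g(t)\}$ is Lebesgue null.*

*Proof.* For $K\in\mathbb N$, let $H_K(t)$ be the event that
$$h^{-1}\big|\{u\le h:|X_{t+u}-X_t|>Ku\}\big|\to0\quad\text{as }h\downarrow0 .$$
If $g$ is $K$-Lipschitz, then $H_K(t)$ holds at almost every $t\in\{X=g\}$, by the Lebesgue density theorem. By stationarity and Fubini's theorem, it suffices to show $\mathbb P(H_K(0))=0$.

Suppose not. Then $\mathbb P(H_K(0))=1$ by Blumenthal's zero–one law. So for small $\varepsilon$, the event
$$G=\Big\{\big|\{u\le h:|X_u|>Ku\}\big|\le h/4\ \text{ for all }h\le2\varepsilon\Big\}$$
has probability greater than $\frac34$. By Rogozin's theorem, we can choose $\varepsilon'>0$ such that the stopping time
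$$\tau=\inf\{t\ge\varepsilon':|X_t|>4Kt\}$$
satisfies $\mathbb P(\tau<\varepsilon)>\frac34$.

By the strong Markov property, with positive probability $\tau<\varepsilon$ and $G$ holds both for $X$ and for $X_{\tau+\cdot}-X_\tau$. On this event,
$$|X_{\tau+u}|\ge3K\tau>K(\tau+u)$$
for a set of $u\in[0,\tau]$ of measure at least $3\tau/4$. This contradicts $G$ at $h=2\tau$. ∎

### Proof of Theorem 3(i)

*Existence.* Consider the Euler scheme
$$U^h_t=x+X_t+\int_0^tb\big(U^h_{h\lfloor s/h\rfloor}\big)\,ds .$$
Fix a path satisfying Lemma 10. Every sequence $h\to0$ has a subsequence along which the integrals converge locally uniformly to a Lipschitz function $D$. Put $U=x+X+D$.

The function $b$ has countably many discontinuities. By Lemma 10, for almost every $s$, the path $X$ is continuous at $s$ and $b$ is continuous at $U_s$. So $U$ solves (1), by dominated convergence.

This gives existence for all $x$ simultaneously. Once uniqueness is known, it also shows that $U^h\to U$ almost surely, so the solution is strong.

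*Uniqueness for nonincreasing $b$.* The distance between two solutions is nonincreasing. So the solution is unique, and it is a nondecreasing, $1$-Lipschitz function of the starting point.

*Uniqueness for nondecreasing $b$.* We reverse time. Fix $t>0$, and let $F_t$ be the set of values at time $t$ of all solutions on $[0,t]$ started from $x$. Almost surely $X_t=X_{t-}$. With the convention $X_{0-}=0$, the process
$$\hat X_u=X_{(t-u)-}-X_{t-},\qquad 0\le u\le t,$$
has the law of $-X$.

The substitution $V_u=U_{(t-u)-}$ is a bijection between solutions of (1) going from $x$ to $y$ and solutions of
$$V_u=y+\hat X_u-\int_0^ub(V_s)\,ds$$
that end at $V_t=x$. This equation has a nonincreasing drift, so it has a unique solution $V^y$, which is monotone in $y$. Hence $F_t=\{y:V_t^y=x\}$ is an interval.

Let $\tilde V^y$ solve the same equation on $[0,\infty)$ with noise $-X$. By Fubini's theorem and Lemma 10,
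$$\int_0^\infty\mathbb E|F_t|\,dt=\int_{\mathbb R}\mathbb E\int_0^\infty\mathbf 1_{\{\tilde V_t^y=x\}}\,dt\,dy=0 .$$
So, almost surely, $F_t$ is a single point for all $t$ in a fixed countable dense set. Right-continuity gives uniqueness. ∎

### Proof of Theorem 3(ii)

Let $\zeta$ have rate $q$. Put $N=\lfloor\zeta/h\rfloor$ and $\rho=e^{-qh}$, so that $\mathbb P(N=k)=(1-\rho)\rho^k$.

We write convolution of finite measures as a product, and $\delta_x$ for the point mass at $x$. Subscripts $+$ and $-$ denote restriction to $(0,\infty)$ and $(-\infty,0]$. Let $P_X$ and $P_Y$ be the laws of $X_h$ and $Y_h$.

The chain $(U^h_{kh})_k$ takes a $P_Y$-step from positive states and a $P_X$-step from the others. So the law $\mu$ of $U^h_{Nh}$ satisfies
$$\mu_+(\delta_0-\rho P_Y)+\mu_-(\delta_0-\rho P_X)=(1-\rho)\delta_x. \tag{14}$$

Let $S_X$ and $I_X$ be the laws of $\max_{k\le N}X_{kh}$ and $\min_{k\le N}X_{kh}$, and define $S_Y,I_Y$ likewise. Spitzer's factorisation [Sp] states that
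$$(1-\rho)(\delta_0-\rho P_X)^{-1}=S_XI_X,$$
and that both factors are compound Poisson laws. Each factor therefore has a convolution inverse, which is a finite signed measure on the same closed half-line. The same holds for $Y$.

Multiplying (14) by $S_XI_Y/(1-\rho)$ gives
$$\mu_+S_XS_Y^{-1}+\mu_-I_YI_X^{-1}=\delta_xS_XI_Y=:\omega .$$
The first term is carried by $(0,\infty)$ and the second by $(-\infty,0]$. Therefore
$$\mu_+S_X=\omega_+S_Y,\qquad\mu_-I_Y=\omega_-I_X. \tag{15}$$

Let $h\to0$. Then $\mu$ converges weakly to the law of $U_\zeta$. The four factors converge to the laws of $\overline X,\underline X,\overline Y,\underline Y$, and $\omega$ converges to the law of $W$.

To pass the restrictions in (15) to the limit, we check that there is no mass at $0$. Lemma 10 gives $\mathbb P(U_\zeta=0)=0$. The law of $\overline X$ is infinitely divisible with zero drift [S, §45], and by Rogozin's theorem it has no mass at $0$. So its Lévy measure is infinite, and it has no atoms. Hence $\mathbb P(W=0)=0$.

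Thus (15) holds in the limit. Take Fourier transforms and divide, which is allowed because infinitely divisible characteristic functions do not vanish. ∎
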